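\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jX}{\langle X\rangle}

\title[The Bernstein problem for the SLCE]
{The Bernstein Problem for the Special Lagrangian Curvature Equation
and Elliptic Weingarten Hypersurfaces}
\author{Claude}
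\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove three results for the special Lagrangian curvature equation (SLCE),
and more generally for every elliptic Weingarten equation $f(\kappa)=\Theta$
whose linearization at $\kappa=0$ is the mean curvature. No concavity, uniform
ellipticity or variational structure is assumed. First, in dimensions
$n\le7$, a continuous viscosity solution on a sufficiently large ball $B_R$ is
classical in $B_{R/2}$ and satisfies $|\kappa|\le C/R$ there, with constants
independent of the solution. Second, in these dimensions every entire solution
is affine. Third, for every $n\ge8$ and every smooth $f$, the equation
$f(\kappa)=0$ has a smooth entire solution which is not affine.

In particular, for $n\le 7$ the singularities of the SLCE, such as those found
by Qiu and Tao, can occur only within a universal distance of the boundary of
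the domain.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $u$ be a function on a domain of $\R^n$, $n\ge2$, and let
$\kappa=(\kappa_1,\dots,\kappa_n)$ be the principal curvatures of its graph
for the upward normal. The special Lagrangian curvature equation (SLCE)
\begin{equation}\label{eq:SLCE}
  \sum_{i=1}^n\arctan\kappa_i=\Theta
\end{equation}
is due to Smith \cite{Smi13} and is modelled on the special Lagrangian
equation of Harvey and Lawson \cite{HL82}. It belongs to the class of
elliptic Weingarten equations
\begin{equation}\label{eq:W}
  f(\kappa)=\Theta,
\end{equation}
where $\Theta\in\R$ and, throughout this paper,
\begin{equation}\label{eq:hyp}
\begin{gathered}
 f\colon\R^n\to\R\ \text{ is continuous, symmetric and nondecreasing in each variable,}\\
 f\ \text{ is $C^1$ near }0,\qquad f(0)=0,\qquad Df(0)=(1,\dots,1).
\end{gathered}
\end{equation}
By symmetry, the last condition only normalizes the requirement $Df(0)\ne0$.

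Interior estimates for these equations usually rest on concavity. For the
special Lagrangian equation they hold at the critical and supercritical phases
\cite{WY14}, while at subcritical phases solutions need not be $C^1$
\cite{MS24}. For the SLCE, Qiu and Zhou \cite{QZ24} obtained curvature
estimates when $\Theta=(n-2)\pi/2$ or the graph is convex. Qiu and Tao
\cite{QT26} then constructed Lipschitz viscosity solutions which are not $C^1$,
for $n=2,3$ and every $\Theta\in(0,\pi/2)$. They, and also Wu \cite{Wu26},
showed that for $n=2$ the a priori curvature estimate fails at these phases.
The question remains whether any regularity or rigidity survives for nonconvex
solutions of subcritical phase.

The model for a positive answer is the minimal surface equation. By the work
of Bernstein, Fleming \cite{Fle62}, De Giorgi \cite{DG65}, Almgren
\cite{Alm66} and Simons \cite{Sim68}, entire minimal graphs are affine for
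$n\le7$. In these dimensions a minimal graph over $B_R$ satisfies
$|\kappa(0)|\le C/R$; see Simon \cite{Sim76}. Both statements fail for
$n\ge8$, by Bombieri, De Giorgi and Giusti \cite{BDG69}. For elliptic
Weingarten surfaces in $\R^3$, the Bernstein problem appears in Rosenberg and
Sa Earp \cite{RS94}. The uniformly elliptic case follows from Simon's theorem
on quasiconformal Gauss maps \cite{Sim77}, and Fern\'andez, G\'alvez and Mira
\cite{FGM23} treated a large class of equations which are not uniformly
elliptic. These methods are two-dimensional. Our concern is the range $n\ge3$,
where we know of no earlier Bernstein theorem without growth conditions for the
SLCE or for general $f$, even under uniform ellipticity.

The purpose of this paper is to show that the whole class \eqref{eq:hyp} has
the same Bernstein theory as the minimal surface equation, with the same
critical dimension. Our first result is a curvature estimate on large balls.

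\begin{theorem}\label{thm:estimate}
Let $f$ satisfy \eqref{eq:hyp}, and let $u\in C(B_R)$ be a viscosity solution
of \eqref{eq:W} in $B_R\subset\R^n$. Suppose that either
\begin{enumerate}
\item[(i)] $n\le7$, or
\item[(ii)] $n$ is arbitrary and $\osc_{B_R}u\le MR$.
\end{enumerate}
There are constants $R_0$ and $C$, depending only on $n$ and $f$ in case
\textup{(i)} and also on $M$ in case \textup{(ii)}, such that if $R\ge R_0$,
then $u\in C^{2,1/2}_{\mathrm{loc}}(B_{R/2})$ and
\[
  \sup_{B_{R/2}}|\kappa|\le\frac CR .
\]
\end{theorem}

By classical elliptic regularity, a viscosity solution of the SLCE in a domain
$\Omega\subset\R^n$, $n\le7$, is therefore real analytic at every point whose
distance from $\partial\Omega$ is at least $R_0(n)$. Solutions on a large ball
$B_R$ exist only when $|\Theta|\le3n/R$, so the theorem concerns small phases.
For $n\ge3$ these are subcritical. Since the examples of \cite{QT26} exist for
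arbitrarily small $\Theta>0$, the condition $R\ge R_0$ cannot be removed.

Our second result is the Bernstein theorem.

\begin{theorem}\label{thm:bernstein}
Let $f$ satisfy \eqref{eq:hyp}, and let $u\in C(\R^n)$ be a viscosity solution
of \eqref{eq:W}. If $n\le7$, then $\Theta=0$ and $u$ is affine. The same holds
for every $n$ if $|u(x)|\le C(1+|x|)$.
\end{theorem}

Our third result shows that the dimension is sharp for each individual smooth
equation, and in particular for the SLCE.

\begin{theorem}\label{thm:example}
Let $n\ge8$, and let $f$ satisfy \eqref{eq:hyp} and be $C^\infty$ near $0$.
Then $f(\kappa)=0$ has a solution $u\in C^\infty(\R^n)$ which is not affine.
\end{theorem}

We describe the main difficulty. When a solution is viewed from far away,
\eqref{eq:W} formally becomes a mean curvature equation. However, there is no
area bound, and nothing is known about $f$ where the curvature is large. A
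priori the rescaled graphs could fold into many sheets, or fill an open set. We
exclude this by a volume inequality which takes the place of a calibration.
For each $Y\in\R^{n+1}$, minimize $x_{n+1}-u(x)$ over the ball of radius $r$
centered at $Y$. At a minimum point $X$ the ball touches a vertical translate
of the graph, so all curvatures there are at most $1/r$. If $r$ is large, the
equation forces them to be small. The map $X\mapsto Y$ then has Jacobian
\[
  \prod_i(1-r\kappa_i)\le e^{-r\sum_i\kappa_i}\le e^{-r\Theta}+o(1).
\]
Thus only the behavior of $f$ near $0$ enters. Applied to both sides of the
graph, the resulting inequality shows that every blow-down minimizes perimeter,
up to a volume term. The same inequality, with paraboloids in place of balls,
shows that a flat solution consists of a single regular sheet, even when it is
nearly vertical.

The measure estimate for contact sets descends from the
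Alexandrov--Bakelman--Pucci method in the form given by Cabr\'e \cite{Cab97}
and Savin \cite{Sav07}. Here it is applied to the foliation by translates, and
it is essential that the constant is asymptotically sharp. The quadratic
improvement of flatness follows the pattern of \cite{Sav07}, and its
combination with a blow-down follows Savin's work on De Giorgi's conjecture
\cite{Sav09}.

For Theorem~\ref{thm:example} we perturb the Bombieri--De Giorgi--Giusti
graph, as del Pino, Kowalczyk and Wei \cite{DKW11} did for the Allen--Cahn
equation. We use their asymptotics for that graph, and their observation that
the cubic curvature term cancels along the Simons cone. Supersolutions of the
Jacobi operator on the leaves of a minimal foliation also play a role in Mooney
and Yang \cite{MY24}. Parallel hypersurfaces, which produce the singularities
in \cite{QT26}, are used here to remove the quadratic part of $f$.

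\section{Preliminaries}\label{sec:prelim}

This section fixes the conventions, extends the viscosity inequalities to test
hypersurfaces with vertical tangent planes, and lists the facts about perimeter
minimizers that we use.

\subsection{Viscosity solutions and scaling}

Points of $\R^{n+1}$ are written $X=(x,t)$, and $e=(0,1)$ is the vertical unit
vector. Balls in $\R^n$ and $\R^{n+1}$ are denoted by $B_r$ and $\BB_r$. The
shape operator of a hypersurface with unit normal $\nu$ is $A=-D\nu$. We write
$f(A)$ for $f$ evaluated at the eigenvalues of $A$. This function of a
symmetric matrix is continuous and nondecreasing, and it is $C^1$ or $C^\infty$
near $0$ when $f$ is \cite{Bal84}. For graphs, \eqref{eq:W} reads
$\cF(Du,D^2u)=\Theta$, where
\begin{equation}\label{eq:cF}
  \cF(p,M)=f\bigl(P(p)^{-1/2}MP(p)^{-1/2}\bigr),\qquad
  P(p)=\sqrt{1+|p|^2}\,(I+p\otimes p).
\end{equation}

\begin{definition}
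A function $u\in C(\Omega)$ is a viscosity subsolution of \eqref{eq:W} if
$\cF(D\varphi,D^2\varphi)\ge\Theta$ at every point where a $C^2$ function
$\varphi$ touches $u$ locally from above. It is a supersolution if the reverse
inequality holds for functions touching from below, and a solution if it is
both.
\end{definition}

Given $u$, we define in $\Omega\times\R$
\[
  \phi(x,t)=t-u(x),\qquad E^-=\{\phi\le0\},\qquad E^+=\{\phi\ge0\},\qquad
  \Sigma=E^-\cap E^+ .
\]
If $u$ is a solution, then $-u$ solves $-f(-\kappa)=-\Theta$, an equation of
the same type. Hence each statement about $E^-$ has a counterpart for $E^+$.
Moreover, $u(Rx)/R$ solves $f_R(\kappa)=R\Theta$, where
\begin{equation}\label{eq:scaling}
  f_R(A):=Rf(A/R)\longrightarrow\tr A
  \qquad\text{locally uniformly as }R\to\infty .
\end{equation}

\subsection{Test hypersurfaces}

\begin{lemma}\label{lem:test}
Let $u$ be a subsolution. Suppose that $\psi\in C^2$, that $\psi|_{E^-}$ has a
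local maximum at $X_0$, and that $D\psi(X_0)\ne0$. Then the level set of $\psi$
through $X_0$, with normal $D\psi/|D\psi|$, satisfies $f(\kappa)\ge\Theta$ at
$X_0$.
\end{lemma}

\begin{proof}
After subtracting $|X-X_0|^4$, the maximum is strict in a small closed ball.
Let $X_k$ maximize $\psi-k^{-1}\exp(k\phi)$ over this ball. The maximal value
is at least $\psi(X_0)-1/k$. Hence $\limsup\phi(X_k)\le0$, and then
$X_k\to X_0$. Differentiating in $t$ gives $\psi_t(X_k)>0$. Also, the
restriction of $\psi$ to $\{\phi\le\phi(X_k)\}$ has a local maximum at $X_k$.
So the level set of $\psi$ through $X_k$ is locally the graph of a function
touching $u+\phi(X_k)$ from above, and it satisfies $f(\kappa)\ge\Theta$ at
$X_k$. Let $k\to\infty$.
\end{proof}

If $u$ is a solution in $B_R$, we can touch $\Sigma$ from either side by a ball
of radius $R/2$. Lemma~\ref{lem:test} gives $f(-2I/R)\le\Theta\le f(2I/R)$, so
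\begin{equation}\label{eq:phase}
  |\Theta|\le 3n/R\qquad\text{if $R$ is large, depending on $f$.}
\end{equation}

\subsection{Perimeter minimizers}

Let $h\in\R$ and let $U\subset\R^{n+1}$ be open. A set $E$ of locally finite
perimeter is \emph{$h$-minimizing} in $U$ if it minimizes $\Per(E)+h|E|$ under
perturbations compactly contained in $U$. We normalize $E$ so that
$\partial E\cap U$ is the support of $|D\chi_E|$. The following facts are
classical. See \cite{Giu84,Mag12} for the first two, and
\cite[Chapter 14]{Giu84} and \cite{Ger74,Giu78} for the third.
\begin{enumerate}
\item[(M1)] Tangent cones to an $h$-minimizing set exist and are
$0$-minimizing. If one of them is a half-space, then $\partial E$ is smooth
near the point.
\item[(M2)] An $L^1_{\mathrm{loc}}$ limit of $0$-minimizing sets is
$0$-minimizing, and the boundaries converge smoothly near regular points of the
limit. If $n+1\le8$, the singular points of a $0$-minimizing set are isolated.
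\item[(M3)] If the subgraph of a bounded function on $\Omega$ is $h$-minimizing
in $\Omega\times\R$, then its boundary is smooth.
\end{enumerate}

We recall De Giorgi's argument \cite{DG65} in the form needed below.

\begin{lemma}\label{lem:cone}
Let $n\le7$, and let $T\subset\R^{n+1}$ be a $0$-minimizing cone with
$0\in\partial T$ and $T-se\subset T$ for all $s>0$. Then $T$ is a half-space.
\end{lemma}

\begin{proof}
By (M2) the link of $\partial T$ is a smooth closed minimal hypersurface of the
sphere, and so it is connected. The function $\xi=\nu\cdot e\ge0$ is homogeneous
of degree zero and solves $\Delta\xi+|A|^2\xi=0$. Integrating over the link
shows that $|A|^2\xi\equiv0$, and hence that $\xi$ is constant. If $\xi>0$,
then $A\equiv0$. If $\xi=0$, then $T$ is invariant under vertical translations,
so the vertex is regular by (M2). In both cases $T$ is a half-space.
\end{proof}

\section{A volume inequality and the blow-down of solutions}\label{sec:blowdown}

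We prove that blow-downs of solutions are $h$-minimizing, and deduce that
solutions on large balls are flat at a large scale.

\subsection{The volume inequality}

We allow a change of variables $\Psi$, which will be used in
Section~\ref{sec:flat}. The normal of a hypersurface $\Psi(S)$ is chosen to
point to the image of the side to which the normal of $S$ points.

\begin{lemma}\label{lem:volume}
Let $u\in C(\Omega)$ be a subsolution of \eqref{eq:W}. Let $\Psi$ be a smooth
diffeomorphism of $\R^{n+1}$, let $Q$ be compact with
$\Psi(Q)\subset\Omega\times\R$, and put $\widetilde E=Q\cap\Psi^{-1}(E^-)$. Let
$V$ be a closed ball or a closed solid paraboloid, let $K\subset\R^{n+1}$ be
compact, and let $J>0$. Assume the following for every $Y\in K$.
\begin{enumerate}
\item[(a)] The set $(Y+V)\cap\widetilde E$ is nonempty and disjoint from
$\partial Q$.
\item[(b)] Let $X\in Q\cap\partial(Y+V)$, and let $\nu$ and $A_V>0$ be the inner
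normal and the shape operator of $\partial(Y+V)$ at $X$. If a smooth
hypersurface $S$ through $X$ has normal $\nu$ and shape operator $A\le A_V$ at
$X$, and $\Psi(S)$ satisfies $f(\kappa)\ge\Theta$ at $\Psi(X)$, then
$\det(I-A_V^{-1}A)\le J$.
\end{enumerate}
Then
\[
  |K|\le J\,\bigl|\widetilde E\cap(K+V)\bigr| .
\]
\end{lemma}

\begin{proof}
Near the projection of $\Psi(Q)$, the sup-convolutions $u_k$ of $u$ are
Lipschitz semiconvex subsolutions which decrease to $u$; see \cite{CIL92}. The
corresponding compact sets $\widetilde E_k$ decrease to $\widetilde E$. Hence
(a) holds for $u_k$ when $k$ is large, and
$|\widetilde E_k\cap(K+V)|\to|\widetilde E\cap(K+V)|$. Condition (b) does not
involve $u$. We may therefore assume that $u$ is Lipschitz and semiconvex.

Put $\widetilde\phi=\phi\circ\Psi$. For $Y\in K$, consider the minimum points
of $\widetilde\phi$ on $(Y+V)\cap Q$, and let $\mathcal C$ be the set of all
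these points as $Y$ varies. By (a), $\mathcal C$ lies in
$\widetilde E\cap(K+V)$, which is a compact subset of the interior of $Q$. It
follows by continuity that $\mathcal C$ is compact. Since $\phi$ is strictly
increasing in $t$, it has no local minima. So a minimum point $X$ associated
with $Y$ lies on $\partial(Y+V)$.

Near $\Psi(X)$, the smooth region $\Psi(Y+V)$ lies above the graph of
$u+\widetilde\phi(X)$ and touches it at $\Psi(X)$. The slope of its boundary at
that point is at most the Lipschitz constant of $u$. Thus, at each point of the
projection of $\Psi(\mathcal C)$, the function $u$ is touched from above by a
paraboloid of fixed opening on a ball of fixed radius. As $u$ is also
semiconvex, it is differentiable at these points and $Du$ is Lipschitz on this
set. Consequently
\[
  \nu=D\widetilde\phi/|D\widetilde\phi|
\]
is well defined and Lipschitz on $\mathcal C$, and $\nu(X)$ is the inner normal
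of $Y+V$ at $X$. Let $\gamma$ be the inverse of the inner Gauss map of
$\partial V$. Then $Y=T(X)$, where
\[
  T(X):=X-\gamma(\nu(X)).
\]
So $T$ is Lipschitz on $\mathcal C$ and $K\subset T(\mathcal C)$.

By Alexandrov's theorem, at almost every $X\in\mathcal C$ the function
$\widetilde\phi$ has a second order Taylor expansion, and its Hessian is the
derivative of $D\widetilde\phi|_{\mathcal C}$. Let $S$ be the level set through
$X$ of the Taylor polynomial, and let $A=-D\nu|_{\nu^\perp}$ be its shape
operator at $X$. The contact gives $A\le A_V$. Since $u$ is a subsolution and is
twice differentiable at the corresponding point, $\Psi(S)$ satisfies
$f(\kappa)\ge\Theta$ at $\Psi(X)$. Now $D\gamma=-A_V^{-1}$, and $DT-I$ takes
values in $\nu^\perp$. Therefore
\[
  0\le\det DT=\det\bigl(DT|_{\nu^\perp}\bigr)=\det(I-A_V^{-1}A)\le J .
\]
The area formula gives $|K|\le J|\mathcal C|$.
\end{proof}

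\subsection{Blow-downs are minimizers}

Let $R_j\to\infty$, and let $u_j\in C(B_1)$ solve $f_{R_j}(\kappa)=h_j$, where
$h_j\to h$. Put $U=B_1\times\R$. After passing to a subsequence, the sets
$E_j^\pm$ converge in the sense of Kuratowski to relatively closed sets
$E^\pm\subset U$. This means that an open set meeting $E^\pm$ meets $E_j^\pm$
for all large $j$, and a compact subset of $U$ missing $E^\pm$ misses $E_j^\pm$
for all large $j$. Clearly $E^-\cup E^+=U$, and $E^--se\subset E^-$ for $s>0$.

\begin{proposition}\label{prop:limit}
The set $E=E^-$ is $h$-minimizing in $U$. The set $E^-\cap E^+$ has measure
zero and equals the support of $|D\chi_E|$.
\end{proposition}

\begin{proof}
\emph{Step 1: sliding balls.}
Fix $r>0$. Let $K$ be a compact set such that
$K_r:=K+\overline\BB_r\subset U$ and $\dist(Y,E^-)<r$ for all $Y\in K$. We
apply Lemma~\ref{lem:volume} to $u_j$, with $\Psi$ the identity,
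$V=\overline\BB_r$, and $Q$ a compact neighborhood of $K_r$. Condition (a) holds
for large $j$ by the compactness of $K$.

To check (b), suppose that $\kappa_i\le1/r$ for all $i$ and
$f_{R_j}(\kappa)\ge h_j$. Put $\ell=n/r+|h|$. For large $j$ we have
$\kappa_i\ge-\ell$ for all $i$, since otherwise
\[
  h_j\le f_{R_j}(-\ell,1/r,\dots,1/r),
\]
and the right side tends to $-|h|-1/r$. So $\kappa$ lies in a fixed compact set,
and \eqref{eq:scaling} gives $\sum\kappa_i\ge h-o(1)$. Hence
$\prod(1-r\kappa_i)\le e^{-rh}+o(1)$. The lemma and its counterpart for $E^+$
yield
\begin{equation}\label{eq:hall}
  |K|\le e^{\pm rh}\liminf_{j\to\infty}|E_j^\pm\cap K_r|
     \le e^{\pm rh}|E^\pm\cap K_r|
  \qquad\text{if }K\subset\{\dist(\cdot,E^\pm)<r\}.
\end{equation}

\emph{Step 2: the two sides do not overlap.}
Let $K\subset E^-\cap E^+$ be compact. The graph of $u_j$ is a null set, so
$|E_j^-\cap K_r|+|E_j^+\cap K_r|=|K_r|$. Adding the first inequalities in
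\eqref{eq:hall} for the two signs, we obtain
\[
  2|K|\le e^{r|h|}|K_r| .
\]
Letting $r\to0$ gives $|K|=0$. Thus $\chi_{E^+}=1-\chi_E$ almost everywhere.

If $X\in E^\pm$, then \eqref{eq:hall} with $K=\overline\BB_{r/2}(X)$ shows that
$|E^\pm\cap\BB_{2r}(X)|>0$ for all small $r$. Conversely, $\chi_E$ is constant
near any point outside $E^-\cap E^+$. So $E^-\cap E^+$ is the support of the
distribution $D\chi_E$.

\emph{Step 3: one-sided inequalities.}
Let $0\le\eta\in C_c^1(U)$, let $d=\dist(\cdot,E)$, and put
$\eta_r(X)=\max_{\overline\BB_r(X)}\eta$. For small $r$, apply \eqref{eq:hall}
to the compact subsets of $\{\eta>s\}\cap\{d<r\}$ and integrate over $s>0$. This
gives
\[
  \int_{\{d<r\}}\eta\le e^{-rh}\int_E\eta_r
  =\int_E\eta+r\int_E\bigl(|D\eta|-h\eta\bigr)+o(r).
\]
The functions $w_r=(1-d/r)_+$ tend to $\chi_E$ in $L^1_{\mathrm{loc}}$, and
$\int\eta|Dw_r|=r^{-1}\int_{\{0<d<r\}}\eta$. By lower semicontinuity, $E$ has
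locally finite perimeter. Arguing in the same way for $E^+$, we get
\begin{equation}\label{eq:onesided}
  \int\eta\,|D\chi_E|\le\int_{E^\pm}\bigl(|D\eta|\pm h\eta\bigr).
\end{equation}

\emph{Step 4: minimality.}
Let $G$ have locally finite perimeter, with $G\triangle E\Subset U$. Choose
$0\le\zeta\in C_c^\infty(U)$ equal to $1$ near the closure of $G\triangle E$,
and let $g$ be a mollification of $\chi_G$. Use \eqref{eq:onesided} on $E^-$
with $\eta=\zeta(1-g)$, and on $E^+$ with $\eta=\zeta g$. By Step 2, the sum of
the two inequalities gives
\[
  \int\zeta\,|D\chi_E|\le\int\zeta|Dg|+\int|D\zeta|\,|g-\chi_E|
  +h\int\zeta\,(g-\chi_E).
\]
As $g\to\chi_G$, the right side tends to
$\int\zeta\,|D\chi_G|+h\int(\chi_G-\chi_E)$. This proves that $E$ is
$h$-minimizing.
\end{proof}

\subsection{Flatness at a large scale}

We say that $\Sigma$ is \emph{$\eps$-flat at scale $\rho$} around
$X_0\in\Sigma$ if $\BB_{4\rho}(X_0)\subset\Omega\times\R$ and, for some unit
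vector $\nu_0$,
\[
  (X-X_0)\cdot\nu_0\le\eps\rho\ \text{ on }E^-\cap\BB_{4\rho}(X_0),\qquad
  (X-X_0)\cdot\nu_0\ge-\eps\rho\ \text{ on }E^+\cap\BB_{4\rho}(X_0).
\]
The vector $\nu_0$ may be horizontal.

\begin{lemma}\label{lem:flat}
Let $0<\eps<1$. There are $\lambda>0$ and $R_1$, depending on $\eps$, $n$, $f$,
and also on $M$ in case \textup{(ii)}, with the following property. If $u$ is as
in Theorem~\ref{thm:estimate} and $R\ge R_1$, then $\Sigma$ is $\eps$-flat
around $(0,u(0))$ at some scale $\rho\in[\lambda R,\eps R/(3n)]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\lambda=1/j$ and $R_j\to\infty$.
Translate them vertically and rescale them to solutions $u_j$ of
$f_{R_j}(\kappa)=h_j$ in $B_1$ with $u_j(0)=0$. By \eqref{eq:phase} we may
assume that $h_j\to h$. Proposition~\ref{prop:limit} gives an $h$-minimizing
limit $E$ with $0\in\partial E$.

In case (i), the tangent cones of $E$ at $0$ are half-spaces by
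Lemma~\ref{lem:cone}. In case (ii), $E$ is the subgraph of a function bounded
by $M$. By (M1) or (M3), $\partial E$ is smooth near $0$, and $E^\pm$ are its
two closed sides. Let $\nu_0$ be its normal at $0$. For some fixed
$\rho\in(0,\eps/(3n))$ we then have
$E^\mp\cap\overline\BB_{4\rho}\subset\{\pm X\cdot\nu_0<\eps\rho\}$. The same
inclusions hold for $E_j^\mp$ when $j$ is large, a contradiction.
\end{proof}

\section{The curvature estimate and the Bernstein theorem}\label{sec:flat}

We prove Theorems~\ref{thm:estimate} and~\ref{thm:bernstein} by combining
Lemma~\ref{lem:flat} with the following regularity result. Since $\Sigma$ is
not known to be a graph in the direction $\nu_0$, the small perturbation
theorem of \cite{Sav07} does not apply. Lemma~\ref{lem:volume} will replace the
Harnack inequality used there.

\begin{proposition}\label{prop:epsreg}
There are $\eps_0\in(0,1)$ and $C$, depending only on $n$ and $f$, with the
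following property. Let $u$ be a viscosity solution of \eqref{eq:W} whose graph
is $\eps$-flat at scale $\rho$ around $X_0=(x_0,u(x_0))$, where
\[
  0<\eps\le\eps_0,\qquad \rho\ge1,\qquad \rho|\Theta|\le\eps .
\]
Then $u$ is $C^{2,1/2}$ near $x_0$, and $|\kappa(X_0)|\le C\eps/\rho$.
\end{proposition}

\subsection{Improvement of flatness}

Rescale by $\rho$, so that $f$ is replaced by $f_\rho$ and the new right side
satisfies $|\Theta|\le\eps$. Use orthonormal coordinates
$(y,z)\in\R^n\times\R$ centered at $X_0$, with $z$-axis in the direction
$\nu_0$. Let $\cF$ be the operator \eqref{eq:cF} associated with $f_\rho$. Since
$Df_\rho(A)=Df(A/\rho)$, the operator $\cF$ is $C^1$ in a fixed neighborhood of
$(0,0)$. There, uniformly in $\rho\ge1$,
\begin{equation}\label{eq:uniform}
  |\cF_p(p,M)|\le C|M|,\qquad
  \cF_M(p,M)\to I\quad\text{as }(p,M)\to(0,0).
\end{equation}

Fix $|y_0|\le1$. Let $\delta>0$ and $0<s\le1$. We say that a polynomial $q$ of
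degree at most two is a \emph{$(\delta,s)$-approximation} if
$\cF(Dq(y_0),D^2q)=\Theta$ and, within the cylinder
$\{|y-y_0|\le s,\ |z|\le1\}$,
\[
  z\le q(y)+\delta s^{5/2}\ \text{ on }E^-,\qquad
  z\ge q(y)-\delta s^{5/2}\ \text{ on }E^+ .
\]
Choose $\theta\in(0,1/4)$ and $C_0$, depending only on $n$, as follows. If $w$
is harmonic in $B_1$ and $|w|\le1$, then its second order Taylor polynomial $m$
at $0$ has coefficients bounded by $C_0-1$, and
$|w-m|\le\frac12\theta^{5/2}$ in $\overline B_\theta$.

\begin{lemma}\label{lem:improve}
There is $\delta_0=\delta_0(n,f)>0$ with the following property. If
$\delta\le\delta_0$, and $q$ is a $(\delta,s)$-approximation with
$\|q\|_{C^2(B_1(y_0))}\le\delta^{3/4}$, then there is a
$(\delta,\theta s)$-approximation of the form
\[
  q(y)+\delta s^{5/2}\,m\bigl((y-y_0)/s\bigr),
\]
where the coefficients of $m$ are bounded by $C_0$.
\end{lemma}

\begin{proof}
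Suppose that there is a sequence of counterexamples with
$\delta=\delta_j\to0$. The solution and the data $\rho,\Theta,y_0,s,q$ all
depend on $j$. Translate so that $y_0=0$, and put
\[
  \tau=\delta s^{5/2},\qquad
  \Psi_j(y,z)=\bigl(sy,\,q(sy)+\tau z\bigr),\qquad
  Q=\overline B_1\times[-3,3].
\]
The compact sets $\widetilde E_j^\pm=Q\cap\Psi_j^{-1}(E^\pm)$ cover $Q$ and
intersect in a null set. Moreover $z\le1$ on $\widetilde E_j^-$ and $z\ge-1$ on
$\widetilde E_j^+$. Along a subsequence they converge in the Hausdorff distance
to sets $\widetilde E^\pm$ which cover $Q$. Define
\[
  \overline w(y)=\max\{z:(y,z)\in\widetilde E^-\},\qquad
  \underline w(y)=\min\{z:(y,z)\in\widetilde E^+\}.
\]
Then $-1\le\underline w\le\overline w\le1$. The function $\overline w$ is upper
semicontinuous, and $\underline w$ is lower semicontinuous.

\emph{Step 1: the limit equation.}
The image under $\Psi_j$ of a graph $z=\varphi(y)$ satisfies
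$f_\rho(\kappa)\ge\Theta$ exactly when $G_j(y,D\varphi,D^2\varphi)\ge0$, where
\[
  G_j(y,p,M)=\frac{s^2}{\tau}\Bigl[
  \cF\Bigl(Dq(sy)+\frac\tau s\,p,\ D^2q+\frac{\tau}{s^2}M\Bigr)
  -\cF\bigl(Dq(0),D^2q\bigr)\Bigr].
\]
The function $G_j$ is nondecreasing in $M$. For bounded $(p,M)$,
\eqref{eq:uniform} shows that the change in the first argument of $\cF$
contributes at most
\[
  C\,\frac{s^2}{\tau}\,\delta^{3/4}\Bigl(\delta^{3/4}s+\frac\tau s\Bigr)
  \le C\delta^{1/2}.
\]
Therefore $G_j(y,p,M)\to\tr M$ locally uniformly.

Suppose that $\overline w-\varphi$ has a strict local maximum at $y_1\in B_1$.
Then $z-\varphi(y)$, restricted to $\widetilde E_j^-$, has local maxima at
points converging to $(y_1,\overline w(y_1))$. By Lemma~\ref{lem:test},
$\Delta\varphi(y_1)\ge0$. Thus $\overline w$ is subharmonic in $B_1$.
Similarly, $\underline w$ is superharmonic.

\emph{Step 2: the two envelopes coincide.}
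Fix $\beta<1$, and let $a$ be so large that $\beta'=\beta+2/\sqrt a<1$. Put
\[
  V=\{z\ge a|y|^2/2\},\qquad Q'=\overline B_{\beta'}\times[-1,1],
\]
and let $K$ be a compact subset of $\{|y|\le\beta,\ -1\le z<\overline w(y)\}$.
We apply Lemma~\ref{lem:volume} with the map $\Psi_j$, composed with the rigid
motion back to the original coordinates.

For $Y\in K$, the interior of $Y+V$ meets $\widetilde E^-$. By compactness, for
large $j$ all the sets $Y+V$ with $Y\in K$ meet $\widetilde E_j^-$. Moreover
$(Y+V)\cap\widetilde E_j^-\subset Q'$. This gives (a).

In (b), the hypersurface $S$ is locally a graph $z=\varphi(y)$. At the point in
question,
\[
  |D\varphi|\le2a,\qquad D^2\varphi\le aI,\qquad
  G_j(y,D\varphi,D^2\varphi)\ge0,
\]
and the determinant to be estimated is $\det(I-D^2\varphi/a)$. If $D^2\varphi$
had an eigenvalue below $-na$, with unit eigenvector $\xi$, then
$D^2\varphi\le aI-(n+1)a\,\xi\otimes\xi$. The last matrix has trace $-a$, so by
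monotonicity and Step 1 this is impossible for large $j$. Hence $D^2\varphi$ is
bounded and $\Delta\varphi\ge-o(1)$. It follows that
$\det(I-D^2\varphi/a)\le e^{-\Delta\varphi/a}\le1+o(1)$.

Lemma~\ref{lem:volume} now gives $|K|\le\liminf|\widetilde E_j^-\cap Q'|$.
Take the supremum over $K$, and argue in the same way for $E^+$. We obtain
\[
  \int_{B_\beta}(1+\overline w)\le\liminf_{j}|\widetilde E_j^-\cap Q'|,\qquad
  \int_{B_\beta}(1-\underline w)\le\liminf_{j}|\widetilde E_j^+\cap Q'| .
\]
Adding these inequalities gives
\[
  2|B_\beta|+\int_{B_\beta}(\overline w-\underline w)\le|Q'|=2|B_{\beta'}| .
\]
Let $a\to\infty$ and then $\beta\to1$. We find that $\overline w=\underline w$
almost everywhere in $B_1$. By the mean value inequalities,
$\overline w\le\underline w$ everywhere in $B_1$. So
$w:=\overline w=\underline w$ is harmonic, and $|w|\le1$.

\emph{Step 3: the new polynomial.}
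Let $m$ be the second order Taylor polynomial of $w$ at $0$. Since
$\Delta m=0$, Step 1 and the intermediate value theorem give $\sigma_j\to0$
with $G_j(0,Dm(0),D^2m+\sigma_jI)=0$. Put $m_j=m+\sigma_j|y|^2/2$. For large
$j$ and $|y|\le\theta$, Hausdorff convergence gives
\[
  z\le m_j(y)+\theta^{5/2}\ \text{ on }\widetilde E_j^-,\qquad
  z\ge m_j(y)-\theta^{5/2}\ \text{ on }\widetilde E_j^+ .
\]
At the remaining points of the rescaled cylinder, where $|z|>3$, the same
inequalities follow from the hypothesis on $q$, because $|m_j|\le2$ on
$\overline B_\theta$. Thus $m_j$ has the required properties, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:epsreg}]
Put $\delta=2\eps$. By \eqref{eq:uniform}, there is $\sigma$ with
$|\sigma|\le\eps$ and $\cF(0,\sigma I)=\Theta$. For each $|y_0|\le1$, the
polynomial $q_0=\sigma|y-y_0|^2/2$ is a $(\delta,1)$-approximation.
Lemma~\ref{lem:improve} produces $(\delta,\theta^k)$-approximations $q_k$ with
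\[
  \|q_{k+1}-q_k\|_{C^2(B_1(y_0))}\le C\delta\theta^{k/2}.
\]
The iteration can be continued for all $k$, since
$\|q_k\|_{C^2(B_1(y_0))}\le C\delta\le\delta^{3/4}$ when $\eps_0$ is small.

Let $q_{y_0}=\lim q_k$ and $v(y_0)=q_{y_0}(y_0)$. The sets $E^\pm$ cover the
cylinder $\overline B_1\times[-1,1]$. Hence, in this cylinder,
$E^-=\{z\le v(y)\}$ and $E^+=\{z\ge v(y)\}$. Summing the corrections in
Lemma~\ref{lem:improve} gives
\[
  |v(y)-q_{y_0}(y)|\le C\delta|y-y_0|^{5/2}\qquad(y,y_0\in\overline B_1).
\]
Therefore $\|v\|_{C^{2,1/2}(B_{3/4})}\le C\delta$, and
$\cF(Dv,D^2v)=\Theta$. This proves the curvature bound.

It remains to exclude a vertical tangent plane at $X_0$. Write $e=(e',e'')$ in
the coordinates $(y,z)$. For small $s>0$, the translate $\Sigma+se$ lies in
$E^+$ and is locally the graph of $v_s(y)=v(y-se')+se''$. So $v_s-v\ge0$. By
\eqref{eq:uniform}, this difference solves a linear uniformly elliptic equation
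with bounded coefficients. Apply the Krylov--Safonov Harnack inequality
\cite[Chapter 9]{GT01}, divide by $s$, and let $s\to0$. It follows that
$e''-e'\cdot Dv$ is either positive or identically zero in $B_{1/2}$. In the
second case $\Sigma$ would contain a segment parallel to $e$, which is
impossible for a graph. Hence $\nu\cdot e>0$ at $X_0$, and $u$ is $C^{2,1/2}$
near $x_0$ by the implicit function theorem.
\end{proof}

\subsection{Proofs of the first two theorems}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Apply Lemma~\ref{lem:flat} with $\eps=\eps_0$. If $R$ is large, the scale $\rho$
which it provides satisfies $\rho\ge\lambda R\ge1$, and
$\rho|\Theta|\le\eps_0$ by \eqref{eq:phase}. By
Proposition~\ref{prop:epsreg}, $u$ is $C^{2,1/2}$ near $0$ and
$|\kappa(0)|\le C/(\lambda R)$. For $x_0\in B_{R/2}$, apply this in the ball
$B_{R/2}(x_0)$, with $2M$ in place of $M$ in case (ii).
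\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernstein}]
Let $R\to\infty$ in Theorem~\ref{thm:estimate}. Then $u\in C^2(\R^n)$ and
$\kappa\equiv0$. So $u$ is affine, and $\Theta=f(0)=0$.
\end{proof}

\section{A nonflat entire solution in dimension eight}\label{sec:example}

We prove Theorem~\ref{thm:example} by perturbing a large dilation of the
Bombieri--De Giorgi--Giusti graph. It suffices to treat $n=8$. For $n>8$, one
applies that case to $f(\kappa_1,\dots,\kappa_8,0,\dots,0)$ and extends the
solution to be constant in the remaining variables.

\subsection{The minimal graph}

Write $x=(x',x'')\in\R^4\times\R^4$, and put
\[
  a=|x'|,\quad b=|x''|,\quad r=|x|,\quad
  \jx=(1+r^2)^{1/2},\quad \jX=(1+|X|^2)^{1/2}.
\]
We use the following form of the theorem of \cite{BDG69}, proved in
\cite[Section~2]{DKW11}. There are a smooth entire solution $u_0$ of the
minimal surface equation and a continuous function $F_0$, homogeneous of degree
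three, both depending only on $(a,b)$, such that
\begin{equation}\label{eq:BDG}
  |u_0-F_0|\le C,\qquad
  C^{-1}\le\frac{F_0}{r(a^2-b^2)}\le C\quad\text{for }a\ne b .
\end{equation}
Let $\Gamma$ be the graph of $u_0$. On $\Gamma$ we have
$\jx\le\jX\le C\jx^3$. On any minimal hypersurface, $L=\Delta+|A|^2$ denotes the
Jacobi operator. The function $\nu\cdot e>0$ solves $L(\nu\cdot e)=0$ on
$\Gamma$, so $L$ satisfies the maximum principle on bounded domains of $\Gamma$.

Put $S_c=\{F_0=c\}\subset\R^8$. Then $S_0=\{a=b\}$ is the Simons cone. The
nonzero principal curvatures of $S_0\times\R$ are $1/r$ and $-1/r$, each with
multiplicity three. On $S_0\times\R$, for $\psi=\psi(r,t)$,
\begin{equation}\label{eq:Lcone}
  L(r^{-2}\psi)=r^{-2}\Bigl(\psi_{rr}+\frac2r\psi_r+\psi_{tt}\Bigr).
\end{equation}

\begin{lemma}\label{lem:asymptotic}
Let $(x_j,t_j)\in\Gamma$, with $r_j=|x_j|\to\infty$ and $t_j/r_j^3\to c$. Then
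$S_c\setminus\{0\}$ is a smooth minimal hypersurface, and $(\Gamma-t_je)/r_j$
converges smoothly to $S_c\times\R$ on compact subsets of $\{r>0\}$.
\end{lemma}

\begin{proof}
The rescaled subgraphs are $0$-minimizing. By \eqref{eq:BDG} they converge in
$L^1_{\mathrm{loc}}$ to $\{F_0\ge c\}\times\R$. Hence $\{F_0\ge c\}$ is
$0$-minimizing in $\R^8$. Its singular points are isolated, so by symmetry only
the origin can be singular. Now use (M2).
\end{proof}

In particular $|\nabla^kA|\le C_k\jx^{-1-k}$ on $\Gamma$. For a function $v$ on
$\Gamma$, let $|v|_{k,X}$ be its $C^{k,1/2}$ norm on the geodesic ball of radius
$c_0\jx$ about $X$, after lengths have been divided by $\jx$. Here $c_0>0$ is
small and fixed. We write $v=O(g)$ if $|v|_{0,X}\le Cg(X)$ for all $X\in\Gamma$.

\begin{lemma}\label{lem:errors}
Let $G_3$ and $G_4$ be symmetric homogeneous polynomials of degrees three and
four in the principal curvatures, and let $w_0=\jx^{-2}\log\jx$. There is a
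constant $c_4$ such that, on $\Gamma$,
\[
  G_3(A)=O\bigl(\jX\jx^{-6}\bigr),\qquad
  G_4(A)-c_4Lw_0=O\bigl(\jX\jx^{-6}\bigr).
\]
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. Where $r\le1/\delta$ or $|t|\ge\delta r^3$, the claims
follow from the curvature bounds. Let $X$ be any other point of $\Gamma$. By
Lemma~\ref{lem:asymptotic} with $c=0$, the set $\Gamma\cap\BB_{r/10}(X)$ is a
normal graph over $S_0\times\R$ which is smoothly close to $S_0\times\R$ at
scale $r$. By \eqref{eq:BDG}, its height is at most $C\jX r^{-2}$. Both
hypersurfaces are minimal, so Schauder estimates apply to the height function.
After lengths are divided by $r$, its $C^4$ norm on a smaller ball is at most
$C\jX r^{-3}$.

On $S_0\times\R$ the principal curvatures are symmetric about zero. Hence
$G_3=0$ there, while $G_4=c_4r^{-4}$ for some $c_4$. By \eqref{eq:Lcone},
$L(r^{-2}\log r)=r^{-4}$ there. On $\Gamma$, the two quantities in the lemma are
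therefore of order $\jX r^{-6}$ and $\jX r^{-7}\log r$, respectively. Replacing
$r$ by $\jx$ causes an error of order $r^{-6}\log r$, which is admissible.
\end{proof}

\subsection{A supersolution for the Jacobi operator}

\begin{lemma}\label{lem:leaf}
For every $c\in\R$, we have $Lr^{-11/4}\le-\frac3{16}r^{-19/4}$ on
$S_c\setminus\{0\}$.
\end{lemma}

\begin{proof}
Each $S_c$ occurs in Lemma~\ref{lem:asymptotic} up to a dilation, so it is
minimal. Put $\mu=x\cdot\nu/r$. Since $\Delta r^2=14$,
\[
  r^{p+2}Lr^{-p}=p^2-5p-p(p+2)\mu^2+r^2|A|^2 .
\]
For $p=11/4$ we have $p^2-5p+6=-3/16$ and $p(p+2)>12$. So it suffices to prove
\begin{equation}\label{eq:leaf}
  r^2|A|^2\le6+12\mu^2 .
\end{equation}
This is clear for $c=0$. We treat $c>0$; for $c<0$, interchange $a$ and $b$.

The hypersurface $S_c$ is generated by a connected curve in $\{0\le b<a\}$ which
meets $\{b=0\}$ orthogonally. Near that point the curve is a graph $a=a(b)$,
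and
\[
  \frac{a''}{1+a'^2}=\frac3a-\frac{3a'}{b}.
\]
Put $k=aa'/b$ and $m=b^2/a^2<1$. Then $a'^2=k^2m$ and
\[
  bk'=3(1-k)(1+k^2m)-k(1-km),\qquad bm'=2m(1-km).
\]
At $b=0$ we have $m=0$ and $k=3/4$. If $k=1$, then $bk'=-(1-m)<0$. If $k=m$,
then $b(k-m)'=3(1-m)^3(1+m)>0$. Hence $m<k<1$ as long as the graph continues.
In particular $0\le a'<1$, so the whole curve is such a graph.

Let $W^2=1+k^2m$. Up to a common sign, the principal curvatures are $1/(aW)$ and
$-k/(aW)$, each with multiplicity three, and $-3(1-k)/(aW)$. Thus
\[
  r^2|A|^2=\frac{(1+m)\bigl(6k+12(1-k)^2\bigr)}{1+k^2m},\qquad
  \mu^2=\frac{(1-km)^2}{(1+m)(1+k^2m)} .
\]
From $m<k<1$ we get $k(1+m)\le1+k^2m$ and $0\le(1-k)(1+m)\le1-km$. These two
inequalities give \eqref{eq:leaf}.
\end{proof}

Define the weight $\omega=\jX^{2/3}\jx^{-11/4}$. On $\Gamma$,
\begin{equation}\label{eq:weight}
  \jx^{-25/12}\le\omega\le C\jx^{-3/4},\qquad
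  \jx^{-5}\le\jX\jx^{-6}\le C\jx^{-2}\omega .
\end{equation}
We use the norms
\[
  \|v\|_2=\sup_{X\in\Gamma}\frac{|v|_{2,X}}{\omega(X)},\qquad
  \|g\|_0=\sup_{X\in\Gamma}\frac{\jx^2|g|_{0,X}}{\omega(X)} .
\]

\begin{lemma}\label{lem:linear}
There are $\Lambda,r_0>0$ such that the function
\[
  \Phi=|X|^{2/3}r^{-11/4}+\Lambda|X|^{-1/12}r^{-2}
\]
is comparable to $\omega$ on $\Gamma\cap\{r\ge r_0\}$ and satisfies there
\begin{equation}\label{eq:super}
  L\Phi\le-\tfrac18|X|^{2/3}r^{-19/4}.
\end{equation}
Moreover, $L$ has a linear right inverse on $\Gamma$ with
$\|L^{-1}g\|_2\le C\|g\|_0$.
\end{lemma}

\begin{proof}
Put $s=r/|X|\le1$. The second term of $\Phi$ is $\Lambda s^{3/4}$ times the
first, so $\Phi$ is comparable to $\omega$. On $S_0\times\R$,
\eqref{eq:Lcone} gives
\[
  L\Phi=|X|^{2/3}r^{-19/4}
  \Bigl(-\frac3{16}+\frac79s^2-\frac{23}{144}\Lambda s^{11/4}\Bigr).
\]
Fix $\Lambda$ so large that the bracket is less than $-1/8$ for $0\le s\le1$.

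Suppose that \eqref{eq:super} fails at points $X_j\in\Gamma$ with
$r_j\to\infty$. Pass to a subsequence to which Lemma~\ref{lem:asymptotic}
applies. If $|X_j|/r_j$ is bounded, then $c=0$. Since $\Phi$ is homogeneous, the
last formula gives a contradiction. Otherwise we may assume that
$|X_j|/r_j\to\infty$. In the rescaled variables,
$|X_j|^{-2/3}r_j^{11/4}\Phi$ then converges smoothly to $r^{-11/4}$, and this
contradicts Lemma~\ref{lem:leaf}. Thus \eqref{eq:super} holds for large $r_0$.
The same argument shows that $Lr^{-11/4}<0$ on $\Gamma\cap\{r\ge r_0\}$ if $r_0$
is large.

Next we correct $\Phi$ on a compact set. Let $\chi\ge0$ be smooth, equal to $1$
on $\{r\le r_0\}$, and supported in $\{r<2r_0\}$. Let $k_R>0$ solve
$Lk_R=-\chi$ in $\Gamma_R=\Gamma\cap\{r<R\}$ with zero boundary values, and let
$M_R$ be its maximum on $\{r\le2r_0\}$. By the maximum principle,
$k_R\le CM_R\jx^{-11/4}$, and $k_R/(\nu\cdot e)$ attains its maximum in
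$\{r\le2r_0\}$.

We claim that $M_R$ stays bounded as $R\to\infty$. Otherwise a subsequence of
$k_R/M_R$ converges to a nonzero solution $k\ge0$ of $Lk=0$, and
$k/(\nu\cdot e)$ attains its maximum. By the strong maximum principle this
quotient is constant. Hence $\nu\cdot e\le C\jx^{-11/4}$, that is,
$|Du_0|\ge C^{-1}r^{11/4}$ for large $r$. Along a ray in $\{b=0\}$ the gradient
of $u_0$ is radial, so this contradicts the cubic growth in \eqref{eq:BDG}.

A subsequence of $k_R$ therefore converges to a solution of $Lk=-\chi$ with
$0\le k\le C\omega$. Extend $\Phi$ from $\{r\ge r_0\}$ to a smooth positive
function on $\Gamma$, add a large multiple of $k$, and multiply by a constant.
This produces $\Phi_1$ with
\[
  0<\Phi_1\le C\omega,\qquad L\Phi_1\le-\jx^{-2}\omega\qquad\text{on }\Gamma .
\]
Given $g$, the solutions of $Lv_R=g$ in $\Gamma_R$ with zero boundary values
satisfy $|v_R|\le\|g\|_0\Phi_1$. They converge as $R\to\infty$, since they are
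monotone in $R$ when $g$ is replaced by its positive or negative part. Call the
limit $L^{-1}g$. Interior Schauder estimates give the stated bound.
\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
\emph{Step 1: removal of the quadratic terms.}
Write $H(\kappa)=\sum\kappa_i$. By symmetry,
$f=H+\alpha|\kappa|^2+\beta H^2$ up to terms of order three. If a hypersurface
has small principal curvatures $\lambda_i$, then its parallel hypersurface
$X-\alpha\nu$ has the same normal and has principal curvatures
$\lambda_i/(1+\alpha\lambda_i)$. For small $\lambda$, define
\[
  \widehat f(\lambda)=\frac{1}{1+\beta H(\lambda)}\,
  f\Bigl(\frac{\lambda_1}{1+\alpha\lambda_1},\dots,
         \frac{\lambda_8}{1+\alpha\lambda_8}\Bigr).
\]
The quadratic terms cancel. Thus $\widehat f=H+G_3+G_4+G_5$, where $G_3,G_4$ are
as in Lemma~\ref{lem:errors}, and $G_5$ is smooth and vanishes to order five at
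$0$.

\emph{Step 2: a fixed point.}
Let $\Gamma_w$ be the normal graph $X+w\nu$ over $\Gamma$, with normal $\nu_w$
and shape operator $A_w$. For small $\eps>0$ we solve
\[
  \mathcal N(w):=\eps^{-1}\widehat f(\eps A_w)=0 .
\]
Write $\mathcal N(w)=\mathcal N(0)+Lw+\mathcal R(w)$, so that
$\mathcal R(0)=0$. After lengths near $X$ are divided by $\jx$, the operator
becomes the mean curvature plus a smooth function of the shape operator of size
$\eps^2\jx^{-2}$. Hence, whenever $|w|_{2,X}$ and $|w'|_{2,X}$ are small
compared with $\jx$,
\begin{equation}\label{eq:remainder}
  |\mathcal R(w)-\mathcal R(w')|_{0,X}
  \le\frac{C}{\jx^{2}}
  \Bigl(\frac{|w|_{2,X}+|w'|_{2,X}}{\jx}+\frac{\eps^2}{\jx^2}\Bigr)|w-w'|_{2,X}.
\end{equation}
Moreover,
\[
  \mathcal N(0)=\eps^2G_3(A)+\eps^3G_4(A)+O\bigl(\eps^4\jx^{-5}\bigr).
\]
We look for a solution of the form $w=v-\eps^3c_4w_0$. It is enough to solve
\begin{equation}\label{eq:fixed}
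  v=-L^{-1}\Bigl[\mathcal N(0)-\eps^3c_4Lw_0
     +\mathcal R\bigl(v-\eps^3c_4w_0\bigr)\Bigr].
\end{equation}
By Lemma~\ref{lem:errors}, \eqref{eq:weight} and \eqref{eq:remainder}, the
bracket has $\|\cdot\|_0$ norm at most $C\eps^2$ when $v=0$. By
\eqref{eq:remainder}, it is Lipschitz in $v$ with constant $C\eps$ on the ball
$\{\|v\|_2\le\eps\}$. For small $\eps$, Lemma~\ref{lem:linear} and the
contraction principle give a solution of \eqref{eq:fixed} with
$\|v\|_2\le C\eps^2$. By elliptic regularity, $w$ is smooth.

\emph{Step 3: the solution is an entire graph.}
Regard $\xi=\nu_w\cdot e$ as a function on $\Gamma$. We have
\[
  |\xi-\nu\cdot e|\le C|\nabla w|
  \le C\eps^2\jx^{-1}\bigl(\omega+\jx^{-2}(1+\log\jx)\bigr).
\]
So $\xi>0$ on $\{r\le r_0\}$ for small $\eps$. Since $\nu\cdot e>0$,
\eqref{eq:weight} also gives $\liminf_{r\to\infty}\xi/\Phi\ge0$. By translation
invariance, $\xi$ solves the linearized equation on $\Gamma_w$,
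\[
  L_w\xi:=a^{ij}\bigl(\nabla_{ij}\xi+(A_w^2)_{ij}\,\xi\bigr)=0,\qquad
  (a^{ij})=D\widehat f(\eps A_w).
\]
At scale $\jx$, the coefficients of $L_w$ differ from those of $L$ by at most
$C\eps$. Since $|\nabla^i\Phi|\le C\jx^{-i}\omega$ for $i\le2$,
\eqref{eq:super} gives $L_w\Phi<0$ on $\{r\ge r_0\}$ for small $\eps$. Therefore
$\xi/\Phi$ has no negative interior minimum in that region. It follows that
$\xi\ge0$ on $\Gamma$, and $\xi>0$ by the strong maximum principle.

Finally, consider the immersion of $\Gamma$ given by
\[
  Z=\eps^{-1}(X+w\nu)-\alpha\nu_w .
\]
Its normal is $\nu_w$, and by Step 1 it satisfies $f(\kappa)=0$. Since $\xi>0$,
its projection to $\R^8$ is a local diffeomorphism. This projection is proper,
because $Z-\eps^{-1}X$ is bounded. It is thus a covering map, and hence a
diffeomorphism. So $Z(\Gamma)$ is the graph of a smooth entire solution. It is
not a hyperplane, since by \eqref{eq:BDG} the graph $\Gamma$ does not lie within
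a bounded distance of any hyperplane.
\end{proof}

\end{document}
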